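\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\pl}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\les}{\lesssim}

\begin{document}
\title[Eventual regularity for the thin-film equation]{Eventual Regularity of the Free Boundary for the Thin-Film Equation with Linear Mobility and Large Data in All Dimensions}
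\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the thin-film equation $\pl_th+\dv(h\nabla\Delta h)=0$ in $\R^d$, $d\ge1$, with zero contact angle, we prove that every nonnegative weak solution with compactly supported initial data becomes a classical solution of the free boundary problem in finite time. If the data have mass $M$ and are supported in a ball of radius $R$, this happens by the time $C(d)R^{d+4}/M$. From then on the wetted region is convex, its boundary is real analytic, and $\sqrt h$ is concave and smooth up to the boundary. The solution and its free boundary converge to the source-type solution in every $C^k$ norm at the optimal rate. No smallness, symmetry, nondegeneracy or connectedness is assumed. The proof uses no comparison principle. It corrects the self-similar ansatz infinitely many times and shows that each correction improves a relative entropy superlinearly.
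\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the free boundary problem for the thin-film equation with linear mobility and zero contact angle:
\begin{subequations}\label{tfe}\begin{align}
&\pl_th+\dv(h\nabla\Delta h)=0,\quad h>0 &&\text{in }\Omega(t),\\
&h=|\nabla h|=0 &&\text{on }\Gamma(t)=\pl\Omega(t),\\
&\mathcal V(\Gamma(t))=\nabla\Delta h\cdot\mathcal N &&\text{on }\Gamma(t),\\
&h=h_0 &&\text{at }t=0.
\end{align}\end{subequations}
Here $h(t,x)$ is the height of the film, $\Omega(t)\subset\R^d$ is the wetted region, and $\mathcal N$ and $\mathcal V$ are the outer normal and the normal velocity of the contact line $\Gamma(t)$. The contact line is nondegenerate if
\begin{equation}\label{nondeg}
-\infty<\nabla_{\mathcal N}\sqrt h<0\quad\text{on }\Gamma(t).
\end{equation}
This has the form of the physical vacuum condition for a gas with density $h$ and adiabatic exponent $3/2$.

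The basic example is the source-type solution of Smyth and Hill \cite{SH,FB}. Put
\[
\sigma(y)=\tfrac12(1-|y|^2),\qquad \kappa=2(d+2),\qquad M_d=\int_{\R^d}\sigma_+^2\,dy,
\]
where $f_\pm=\max\{\pm f,0\}$. The source-type solution with mass $M$ and initial radius $R$ is
\begin{equation}\label{source}
\bar h=A\theta^{-d}\sigma_+^2(x/\theta),\qquad \theta(t)=\big(R^{d+4}+(d+4)\kappa At\big)^{\frac1{d+4}},\qquad A=M/M_d .
\end{equation}
It is a Barenblatt profile whose support expands at a sub-linear rate.

There are two theories for \eqref{tfe}. Nonnegative weak solutions exist for general data \cite{BF,BBD,BP,DGG,MMS}, and after rescaling they converge to \eqref{source} in integral norms \cite{CT,CU,MMS}. Such convergence says little about the free boundary. It allows dry spots, satellite droplets and a wildly oscillating contact line at arbitrarily late times. Classical solutions with a smooth contact line have been constructed for data close to an explicit profile \cite{GKO,John,Gnann,Seis}. The result closest to ours is that of Seis \cite{Seis}. It requires $\sqrt{h_0}$ to be close to the source-type profile in the Lipschitz norm on its support, so the initial contact line is already nondegenerate and almost spherical.

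The question is whether the two theories meet: \emph{does a weak solution with compactly supported data eventually become classical?} For the porous medium equation the corresponding theorem is due to Caffarelli, V\'azquez and Wolanski \cite{CVW,CW}, Koch \cite{Koch}, and Kienzler, Koch and V\'azquez \cite{KKV}; see \cite{LV} for eventual concavity. The passage from weak to regular solutions there rests on the comparison principle, which fails for \eqref{tfe}. As far as we know, the question has remained open for the thin-film equation even when $d=1$. We answer it affirmatively in every dimension.

Our weighted estimates follow those used by Zeng \cite{Zeng} for damped Euler flows near Barenblatt solutions. There the self-similar ansatz is corrected so that it becomes an exact solution, and the perturbation is divided by the dilation factor and studied on a fixed ball. Each derivative then raises the power of the weight $\sigma$ by one, and the commutators are expressed through angular momentum derivatives. We cannot apply this method to a weak solution, whose support need not be the image of a ball. We apply its weighted estimates to the ansatz instead. Our main argument is an iteration that corrects the ansatz infinitely often. One step consists of three facts.
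\begin{enumerate}
\item The entropy of a weak solution relative to any classical solution near \eqref{source} controls the time integral of a relative Fisher information.
\item The classical contact line advances, while the small amount of liquid ahead of it hardly moves. After a short time all of that liquid lies within a small distance $\ell$ of the contact line.
\item At such a time a smooth correction of the ansatz makes the relative entropy smaller by a positive power of $\ell$.
\end{enumerate}
We can take $\ell$ to be a small power of the relative entropy. The iteration then converges superlinearly and uses a finite amount of time, after which the weak solution coincides with the limit of the corrected classical solutions.

We close the introduction with further related work and the origin of our tools. The entropy $\int h^{3/2}$ was used for convergence to \eqref{source} by Carrillo and Toscani \cite{CT} and by Matthes, McCann and Savar\'e \cite{MMS}. Lemma \ref{lem-rel} extends their computation to a moving reference solution, in the spirit of the relative entropy method \cite{Daf}. The support estimate adapts the method of \cite{Bernis,BDGG,DGiG} to a moving region. The change of variables in Section 2 is that of \cite{Seis}, and analyticity comes from Angenent's parameter trick \cite{Ang}, as in \cite{Koch,Seis}. The existence and smoothness of small classical solutions are known from \cite{Seis}. We give a short proof because we need stability in a high norm up to the initial time. The linearized spectrum was found in \cite{BW,MS}, and refined asymptotics for small perturbations in \cite{Gnann,SW}. For recent work on other thin-film models, see \cite{GI} on perturbative stability with gravity and \cite{HJ} on positivity for larger mobility exponents.

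\section{Reformulation of the problem and main results}
\subsection{Self-similar variables, ansatz, and perturbations}
A \emph{weak solution} of \eqref{tfe} is a nonnegative function
\[
h\in C([0,\infty);L^1(\R^d))\cap L^2_{\rm loc}([0,\infty);H^2(\R^d))
\]
with $h(0)=h_0$ and
\begin{equation}\label{weak}
\iint\big(h\,\pl_t\varphi-\Delta h\,\dv(h\nabla\varphi)\big)\,dx\,dt=0\quad\text{for all }\varphi\in C_c^\infty((0,\infty)\times\R^d).
\end{equation}
The $H^2$ regularity encodes the zero contact angle. Testing with cut-off functions shows that the mass is conserved. We assume throughout that
\begin{equation}\label{data}
0\le h_0\in L^{3/2}(\R^d),\qquad \int h_0=M>0,\qquad \int xh_0=0,\qquad \supp h_0\subset\overline{B_R}.
\end{equation}
The third condition only fixes the origin. By \cite{MMS}, a weak solution exists in every dimension whenever $h_0\ge0$ has finite mass, finite second moment and finite entropy $\int h_0\ln h_0$. This covers \eqref{data}.

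With $\theta$ and $A$ as in \eqref{source}, set
\begin{equation}\label{rescale}
h(t,x)=A\theta^{-d}u(\tau,x/\theta),\qquad \tau=\kappa^{-1}\ln(\theta/R).
\end{equation}
Then $u$ has mass $M_d$ and $\supp u(0)\subset\overline{B_1}$. Calling the new space variable $x$ again, we have in the weak sense
\begin{equation}\label{conf}
\pl_\tau u+\dv\big(u(\nabla\Delta u-\kappa x)\big)=0 .
\end{equation}
For a smooth function $q$ of either sign define
\begin{equation}\label{VR}
\begin{split}
V[q]&=\nabla\Delta q^2-\kappa x=2q\nabla\Delta q+2\Delta q\nabla q+4\nabla^2q\,\nabla q-\kappa x,\\
\mathcal R[q]&=-V[q]\cdot\nabla q-\tfrac12q\dv V[q].
\end{split}
\end{equation}
Then $V[\sigma]=0$ and $\pl_\tau q^2+\dv(q^2V[q])=2q(\pl_\tau q-\mathcal R[q])$. Suppose that $\pl_\tau q=\mathcal R[q]$ on $\{q\ge0\}$ and $\nabla q\ne0$ on $\{q=0\}$. Then $\{q=0\}$ moves with the velocity $V[q]$, and $u=q_+^2$ corresponds to a classical solution of \eqref{tfe}--\eqref{nondeg}.

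We parametrize such functions $q$ by perturbations $\omega$ on the unit ball $\B$. Fix a linear extension operator which is bounded from $C^k(\overline\B)$ to $C^k_c(B_{3/2})$ for $0\le k\le5$, and denote the extension of $\omega$ by the same letter. If $\|\omega\|_{C^5}$ is small, then $\eta(y)=(1+\omega(y))y$ is a diffeomorphism of $\R^d$. We define the ansatz $q=q[\omega]$ by
\begin{equation}\label{ansatz}
q\circ\eta=(1+\omega)^2\sigma,\qquad\text{equivalently}\qquad (q-\sigma)\circ\eta=\omega+\tfrac12\omega^2 .
\end{equation}
Thus $\{q>0\}=\eta(\B)$, $q=\sigma$ outside $B_{3/2}$, and $\|q-\sigma\|_{C^5}\le C\|\omega\|_{C^5}$. On $\overline{B_2}$ the function $q_-$ is comparable to the distance from $\{q>0\}$. Also
\begin{equation}\label{inverse}
\eta^{-1}(x)=x\,(2q(x)+|x|^2)^{-1/2},
\end{equation}
so $q_+$ determines $\omega$ on $\B$.

Write $\pl$ for derivatives in $y$ and put $\Lambda=1+\omega+y\cdot\pl\omega$. The chain rule gives $(\nabla f)\circ\eta=\nabla_\eta(f\circ\eta)$, where
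\begin{equation}\label{chain}
\nabla_\eta=\frac1{1+\omega}\Big(\pl-\frac{\pl\omega}{\Lambda}\,y\cdot\pl\Big),\qquad\text{and}\qquad (\pl_\tau q)\circ\eta=\frac{(1+\omega)^2}{\Lambda}\pl_\tau\omega .
\end{equation}
So the equation $\pl_\tau q=\mathcal R[q]$ on $\{q\ge0\}$ becomes
\begin{equation}\label{pert}
\pl_\tau\omega=\mathcal F(\omega):=\Lambda(1+\omega)^{-2}\,\mathcal R[q]\circ\eta\qquad\text{on }\overline\B .
\end{equation}
In $\mathcal R[q]$, third derivatives of $q$ occur linearly with a factor $q$, and fourth derivatives occur linearly with a factor $q^2$. Hence $\mathcal F(\omega)$ is a polynomial in $y$, $(1+\omega)^{-1}$, $\Lambda^{-1}$ and the components of
\[
\mathbf D\omega=(\omega,\ \pl\omega,\ \pl^2\omega,\ \sigma\pl^3\omega,\ \sigma^2\pl^4\omega).
\]
We have $\mathcal F(0)=0$, and the linear part of $\mathcal F$ is $(2y\cdot\pl-\sigma\Delta)\Delta(\sigma\omega)$. Therefore
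\begin{equation}\label{lin}
\mathcal F(\omega)=-\cA\omega+N(\omega),\qquad \cA=\cL(\cL+d),\qquad \cL=-\sigma\Delta+2y\cdot\pl ,
\end{equation}
where $N$ is a power series in $\mathbf D\omega$ that starts with quadratic terms.

\subsection{Notation and main results}
For $u\ge0$ and an ansatz $q$ we always write
\[
w=\sqrt u,\qquad g=w-q,\qquad z=w-q_+,\qquad U=u-q_+^2 .
\]
The relative entropy density is
\begin{equation}\label{density}
\mathfrak h=\tfrac23u^{3/2}-qu+\tfrac13q_+^3=q_-u+\tfrac13z^2(2w+q_+)\ge0 .
\end{equation}
The relative entropy and the relative Fisher information are
\[
\sH(u|q)=\int_{\R^d}\mathfrak h\,dx,\qquad \sI(u|q)=\int_{\R^d}|w\nabla g|^2dx,\qquad\text{where}\quad w\nabla g=\tfrac12\nabla u-w\nabla q .
\]
Note that $\sH(u|q)=0$ only if $u=q_+^2$. Finally, let $\beta_1=1$ and $\beta_d=2/(d+2)$ for $d\ge2$.

\begin{thm}\label{main}
Let $d\ge1$. There is a constant $C_*$, depending only on $d$, such that every weak solution of \eqref{tfe} with data \eqref{data} has the following properties for
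\[
t\ge T_*=C_*R^{d+4}/M .
\]
\begin{enumerate}
\item[(i)] The set $\Omega(t)=\{h(t)>0\}$ is bounded and uniformly convex. Its boundary is real analytic in space and time and moves strictly outwards.
\item[(ii)] The function $\sqrt h$ is $C^\infty$ on $\{(t,x):t\ge T_*,\ x\in\overline{\Omega(t)}\}$ and uniformly concave on each $\Omega(t)$. The equation and boundary conditions in \eqref{tfe}, and condition \eqref{nondeg}, hold classically.
\item[(iii)] There is a smooth function $\omega(t,y)$ such that $y\mapsto\theta(1+\omega)y$ maps $\B$ diffeomorphically onto $\Omega(t)$ and
\[
h\big(t,\theta(1+\omega)y\big)=A\theta^{-d}(1+\omega)^4\sigma^2(y),\qquad y\in\B .
\]
For every $k\ge0$ there is $C_k=C_k(d)$ such that
\begin{equation}\label{rate}
\|\omega(t)\|_{C^k(\overline\B)}\le C_k\big(Mt/R^{d+4}\big)^{-\beta_d}\qquad\text{for }t\ge C_kR^{d+4}/M .
\end{equation}
\end{enumerate}
\end{thm}

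\begin{rmk}
The theorem applies to every weak solution, however it was constructed. No energy or entropy inequality is assumed. When $d=1$, part (i) says that $\Omega(t)$ is a single interval whose end points are analytic in $t$.
\end{rmk}

\begin{rmk}
The form of $T_*$ is dictated by scaling. The exponent $\beta_d$ is optimal. Indeed, $\mathcal R$ preserves even quadratic polynomials, on which $\pl_\tau q=\mathcal R[q]$ is an ordinary differential equation. At fixed mass, $\sigma$ is a sink of this equation, and its slowest linear mode has exactly the rate \eqref{rate}; see \eqref{gap}.
\end{rmk}

\begin{rmk}
The linear mobility is essential in the identity \eqref{relid}. We make no claim for other mobility exponents.
\end{rmk}

\section{A regularity criterion}
From now on $(t,x)$ denote the variables of \eqref{conf} unless stated otherwise, and $u(t)$ is a rescaled weak solution with data \eqref{data}.

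The operator $\cL=-\sigma^{-1}\dv(\sigma^2\pl\,\cdot)$ is symmetric and nonnegative in $L^2(\B,\sigma dy)$, and it does not raise the degree of a polynomial. So it has an orthonormal basis of polynomial eigenfunctions. For even $n\ge0$ put
\[
[f]_n^2=\sum_{j\le n}\int_\B\sigma^{n+1}|\pl^jf|^2dy,\qquad \|f\|_n=\|(1+\cL)^{n/2}f\|_{L^2(\B,\sigma dy)} .
\]
These norms are equivalent by Lemma \ref{lem-equiv} below. Let $X^n$ be the completion of the polynomials under $\|\cdot\|_n$. For a compact interval $I$ of length at most one, let
\[
\cZ^n(I)=C(I;X^{n+2})\cap L^2(I;X^{n+4}),\qquad \cY^n(I)=C(I;X^{n-2})\cap L^2(I;X^n),
\]
each with the sum of the two norms. Theorem \ref{main} will be deduced from the following criterion.

\begin{thm}\label{crit}
Let $n\ge d+12$ be even and let $\delta>0$. There is $\epsilon_0=\epsilon_0(d,n,\delta)>0$ such that, if
\[
\sH(u(t_0)|\sigma)\le\epsilon_0\qquad\text{and}\qquad\supp u(t_0)\subset\overline{B_{1+\epsilon_0}}
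\]
for some $t_0\ge0$, then $u=q[\omega]_+^2$ on $I=[t_0+\frac12,t_0+1]$, where $\omega$ solves \eqref{pert} and $\|\omega\|_{\cZ^n(I)}\le\delta$.
\end{thm}

The constants $c,C>0$ depend only on $d$, and on $n$ when it is present. We write $a\les b$ for $a\le Cb$. We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$.

\subsection{Basic inequalities I}
This subsection concerns smooth functions on $\overline\B$. Integrating $\dv(\sigma^{a+1}f^2y)$ over $\B$ gives the Hardy inequality
\[
\int_\B\sigma^af^2\le C(a)\int_\B\sigma^{a+2}(f^2+|\pl f|^2),\qquad a\ge0 .
\]
Applying it $n-j$ times, we get
\begin{equation}\label{hardy}
\int_\B\sigma^a|\pl^jf|^2\les[f]_n^2\qquad\text{if }j\le n\text{ and }a\ge\max\{0,2j-n+1\}.
\end{equation}

\begin{lem}\label{lem-weight}
For even $n\ge0$,
\begin{align}
&[f]_n+[\pl f]_n+[\sigma\pl^2f]_n\les[f]_{n+2},\qquad[\mathbf Df]_n\les[f]_{n+4},\label{map}\\
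&\|f\|_{C^k(\overline\B)}\les[f]_n\qquad\text{if }n>d+2k+2,\label{emb}\\
&[f_1f_2]_n\les[f_1]_{n-2}[f_2]_n+[f_1]_n[f_2]_{n-2}\qquad\text{if }n\ge d+6.\label{prod}
\end{align}
\end{lem}

\begin{proof}
The first bound in \eqref{map} follows from \eqref{hardy}, and the second follows by using the first twice. By \eqref{hardy}, $[f]_n$ controls the norm of $H^{n/2-1}(\B)$, which gives \eqref{emb}.

For \eqref{prod}, let $i+j\le n$ and, by symmetry, $i\le n/2$. Put $m=\lfloor d/2\rfloor+1$, so that $n\ge2m+4$. The derivatives of $\sigma^i\pl^if_1$ of order at most $m$ are bounded by terms $\sigma^{(i-l)_+}|\pl^{i'}f_1|$ with $0\le l\le m$ and $i'\le i+m-l\le n-2$. So the Sobolev inequality and \eqref{hardy} give $\|\sigma^i\pl^if_1\|_{L^\infty}\les[f_1]_{n-2}$. Also $\int\sigma^{n+1-2i}|\pl^jf_2|^2\les[f_2]_n^2$ by \eqref{hardy}. The Leibniz rule completes the proof.
\end{proof}

\subsection{Basic inequalities II}
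This subsection concerns nonnegative functions on $\R^d$ at a fixed time. If $0\le f\in H^2$, then $\nabla f$ and $\nabla^2f$ vanish a.e.\ on $\{f=0\}$. Derivatives of powers of $f$ are defined on $\{f>0\}$ by the chain rule, and integrands that contain them, or negative powers of $f$, are set to zero on $\{f=0\}$.

We mollify with the positive kernel $\rho(x)=\prod_{i}(\pi\cosh x_i)^{-1}$ and write $f_\epsilon=\epsilon^{-d}\rho(\cdot/\epsilon)*f$. Since $|\nabla^j\rho|\le C_j\rho$, every nonnegative $f\not\equiv0$ in $L^2$ satisfies
\begin{equation}\label{harnack}
f_\epsilon>0,\qquad|\nabla^jf_\epsilon|\le C_j\epsilon^{-j}f_\epsilon .
\end{equation}
This justifies the integrations by parts for mollified functions below.

\begin{lem}\label{lem-jet}
Let $0\le f\in H^2(\R^d)$ and $\mathbf j(f)=(f,\nabla f,\nabla^2f,\nabla f\otimes\nabla f/f)$. Then $\|\mathbf j(f_\epsilon)\|_{L^2}\les\|f\|_{H^2}$, and $\mathbf j(f_\epsilon)\to\mathbf j(f)$ in $L^2$ as $\epsilon\to0$.
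\end{lem}

\begin{proof}
From $\int|\nabla f_\epsilon|^4f_\epsilon^{-2}=\int f_\epsilon^{-1}\dv(|\nabla f_\epsilon|^2\nabla f_\epsilon)$ and the Cauchy inequality we get the well-known bound $\int|\nabla f_\epsilon|^4f_\epsilon^{-2}\les\int|\nabla^2f|^2$ (cf.\ \cite{LiVi}). By Fatou's lemma, $|\nabla f|^2/f\in L^2$. The Cauchy inequality also gives $|\nabla f_\epsilon|^2/f_\epsilon\le(|\nabla f|^2/f)_\epsilon$. The right side converges in $L^2$, and its limit vanishes on $\{f=0\}$. Dominated convergence finishes the proof.
\end{proof}

For $0\le u\in L^1\cap H^2$ define
\[
\sD(u)=\int\big(u^{1/2}|\nabla^2u|^2+u^{-3/2}|\nabla u|^4\big),\qquad S=w^3\big(\tfrac23\Delta w\,\mathrm{Id}+\tfrac43\nabla^2w\big).
\]
The integrand of $\sD$ is comparable to $w^3|\nabla^2w|^2+w|\nabla w|^4$, and $w|\nabla w|^4$ is a constant multiple of $|\nabla u^{5/8}|^4$. We shall use the Gagliardo--Nirenberg inequalities
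\begin{align}
\int f^4&\les\Big(\int|\nabla f|^4\Big)^{a_1}\Big(\int |f|^{8/5}\Big)^{\frac52(1-a_1)},&a_1&=\frac{3d}{3d+8},\label{GN1}\\
\int f^4&\les\Big(\int|\nabla f|^4\Big)^{a_2}\Big(\int |f|^{12/5}\Big)^{\frac53(1-a_2)},&a_2&=\frac d{d+6}.\label{GN2}
\end{align}
In particular, the choice $f=u^{5/8}$ gives
\begin{equation}\label{GN3}
\int u^{5/2}\les\sD(u)^{a_1}\Big(\int u\Big)^{\frac52(1-a_1)} .
\end{equation}

\begin{lem}\label{lem-stress}
Let $0\le u\in L^1\cap H^2$ with $\sD(u)<\infty$, and let $\zeta\in C_b^2(\R^d)$. Then
\begin{equation}\label{stress}
\int\Delta u\,\dv(u\nabla\varphi)=\int S:\nabla^2\varphi\qquad\text{for }\varphi=\zeta\text{ and for }\varphi=\zeta w .
\end{equation}
If in addition $0\le\zeta\le1$ and $|\nabla\zeta|^2+|\nabla^2\zeta|\les\ell^{-2}$ on $\{u>0\}$, then
\begin{equation}\label{coer}
\int S:\nabla^2(\zeta^4w)\ge c\int\zeta^4\big(w^3|\nabla^2w|^2+w|\nabla w|^4\big)-C\ell^{-4}\int_{\{\zeta>0\}}w^5 .
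\end{equation}
\end{lem}

\begin{proof}
For smooth positive $u$, direct differentiation gives $u\nabla\Delta u=\dv S$. If $\varphi=\zeta$, both integrands in \eqref{stress} are quadratic forms in $\mathbf j(u)$ with bounded coefficients. So \eqref{stress} passes from $u_\epsilon$ to $u$ by Lemma \ref{lem-jet}.

Next, $f=u^{5/4}$ belongs to $H^2$. This follows from \eqref{GN3} and $\sD(u)<\infty$ by differentiating $(u+s)^{5/4}$ twice and letting $s\downarrow0$. If $\varphi=\zeta w$, both integrands in \eqref{stress} are quadratic forms in $\mathbf j(f)$, so the identity passes from $(f_\epsilon)^{4/5}$ to $u$. The same argument gives $\int\dv(\zeta^4w^2|\nabla w|^2\nabla w)=0$. By Young's inequality this implies
\[
\int\zeta^4w|\nabla w|^4\les\int\zeta^4w^3|\nabla^2w|^2+\ell^{-4}\int_{\{\zeta>0\}}w^5 .
\]
Finally,
\[
S:\nabla^2(\zeta^4w)\ge\tfrac43\zeta^4w^3|\nabla^2w|^2-Cw^3|\nabla^2w|\big(\ell^{-1}\zeta^3|\nabla w|+\ell^{-2}\zeta^2w\big).
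\]
Another use of Young's inequality proves \eqref{coer}.
\end{proof}

The next lemma is a nonlinear Hardy inequality. It needs no information on the zero set of $u$.

\begin{lem}\label{lem-nh}
Let $q=q[\omega]$ with $\|\omega\|_{C^5}$ small, and let $0\le u\in H^1$ be supported in $\overline{B_2}$. Then
\begin{equation}\label{nh}
\|z\|_{L^2}^2+\|U\|_{H^1}^2\les\sH(u|q)+\sI(u|q).
\end{equation}
\end{lem}

\begin{proof}
The function $\mathfrak h_+=\frac23u^{3/2}-q_+u+\frac13q_+^3=\frac13z^2(2w+q_+)$ belongs to $W^{1,1}$ and satisfies $0\le\mathfrak h_+\le\mathfrak h$. Its gradient is
\[
\nabla\mathfrak h_+=2z\,w\nabla g+(1+\mathbf 1_{\{q\le0\}})z^2\nabla q .
\]
Multiply by $\nabla q$ and integrate by parts. This gives $\|z\nabla q\|_{L^2}^2\le C\sH+2\sI^{1/2}\|z\nabla q\|_{L^2}$. Where $|\nabla q|\le\frac14$ we have $q\ge\frac14$, and so $z^2\le12\mathfrak h$. This proves the bound for $z$. The bound for $U$ follows from $\nabla U=2w\nabla g+2z\nabla q$ and the Poincar\'e inequality.
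\end{proof}

\section{Energy estimates for the ansatz}
This section constructs the classical solutions with which $u$ will be compared.

\begin{prop}\label{prop-ans}
Let $n\ge d+12$ be even. There are $\delta_n>0$ and $C_n\ge1$ with the following properties on every interval $I=[t_1,t_2]$ of length at most one. Call a solution of \eqref{pert} \emph{small} if $\|\omega\|_{\cZ^n(I)}\le\delta_n$.
\begin{enumerate}
\item[(i)] Every datum with $\|\omega(t_1)\|_{n+2}\le\delta_n/C_n$ generates a small solution.
\item[(ii)] Any small solutions $\omega$ and $\tilde\omega$ satisfy
\begin{align}
&\|\omega-\tilde\omega\|_{\cZ^n(I)}\le C_n\|\omega(t_1)-\tilde\omega(t_1)\|_{n+2},\label{lip}\\
&\|\omega(t_2)-e^{-(t_2-t_1)\cA}\omega(t_1)\|_{n+2}\le C_n\|\omega(t_1)\|_{n+2}^2,\label{quad}\\
&\sup_I\big(\|q[\omega]-\sigma\|_{C^5}+\|\pl_tq[\omega]\|_{C^1}\big)\le C_n\|\omega\|_{\cZ^n(I)}.\label{close}
\end{align}
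\item[(iii)] A small solution is $C^\infty$ on $(t_1,t_2)\times\overline\B$, and its restriction to $(t_1,t_2)\times\pl\B$ is real analytic.
\end{enumerate}
\end{prop}

The proposition remains true when $\delta_n$ is decreased. We do this finitely many times without comment.

\subsection{The linear operator}
Let $\bar\pl$ denote the angular momentum derivatives $\bar\pl_{ij}=y_i\pl_j-y_j\pl_i$. They commute with $\cL$. The commutator \eqref{comm} below is the weight-raising device of \cite[Section 4.2]{Zeng}.

\begin{lem}\label{lem-equiv}
For every even $n\ge0$, the norms $[\cdot]_n$ and $\|\cdot\|_n$ are equivalent on polynomials.
\end{lem}

\begin{proof}
The bound $\|f\|_n\les[f]_n$ follows from \eqref{map}. For the converse put $\cL_a=-\sigma\Delta+(a+1)y\cdot\pl=-\sigma^{-a}\dv(\sigma^{a+1}\pl\,\cdot)$, so that $\cL=\cL_1$. Then
\[
\sigma^{a+1}\pl\cL_af=-\tfrac1{a+2}\pl(\sigma^{a+2}\Delta f)-\tfrac{a+1}{a+2}\dv(\sigma^{a+2}\pl^2f)+(a+1)\sigma^{a+1}\pl f .
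\]
Multiplying by $\pl f$ and integrating, we find
\begin{equation}\label{bochner}
\int_\B\sigma^a(\cL_af)^2=\int_\B\sigma^{a+2}\big(\tfrac1{a+2}(\Delta f)^2+\tfrac{a+1}{a+2}|\pl^2f|^2\big)+(a+1)\int_\B\sigma^{a+1}|\pl f|^2 .
\end{equation}
Since $y_i\Delta=(y\cdot\pl)\pl_i+\sum_j\bar\pl_{ij}\pl_j$, the Leibniz rule gives, for $|\alpha|=n$,
\begin{equation}\label{comm}
|\pl^\alpha\cL f-\cL_{n+1}\pl^\alpha f|\les n\big(|\pl^n\bar\pl f|+|\pl^nf|\big).
\end{equation}
Apply \eqref{bochner} to $\pl^\alpha f$ with $a=n+1$. The result is
\[
[f]_{n+2}\les[f]_n+[\cL f]_n+n[\bar\pl f]_n .
\]
For $n=0$ this reads $[f]_2\les\|f\|_2$. Hence $\|\bar\pl f\|_0\les\|f\|_2$ by \eqref{map}, and so $\|\bar\pl f\|_n\les\|f\|_{n+2}$ for every even $n$. Induction on $n$ finishes the proof.
\end{proof}

If $Y_l$ is a homogeneous harmonic polynomial of degree $l$, then
\[
\cL(|y|^{2k}Y_l)=\big(2l+4k+k(2k+2l+d-2)\big)|y|^{2k}Y_l+\text{terms of lower degree}.
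\]
So on the orthogonal complement of the affine functions, the least eigenvalue of $\cL$ is $4$ if $d\ge2$ and $5$ if $d=1$. The least eigenvalue of $\cA$ on that space is therefore
\begin{equation}\label{gap}
\mu=\kappa(d+4)\beta_d ,
\end{equation}
and it is attained by even quadratic polynomials.

\subsection{The nonlinear problem}
We prove parts (i) and (ii) of Proposition \ref{prop-ans}. Let $\mathcal K(f,F)$ be the solution of $\pl_t\omega+\cA\omega=F$ with $\omega(t_1)=f$. Its coefficient $\omega_\lambda$ along an eigenfunction of $\cL$ with eigenvalue $\lambda$ solves $\omega_\lambda'+\lambda(\lambda+d)\omega_\lambda=F_\lambda$. Hence
\[
(1+\lambda)^2\sup_I\omega_\lambda^2+(1+\lambda)^4\int_I\omega_\lambda^2\les(1+\lambda)^2f_\lambda^2+\int_IF_\lambda^2 .
\]
Multiplying by $(1+\lambda)^n$ and summing, we obtain
\begin{equation}\label{maxreg}
\|\mathcal K(f,F)\|_{\cZ^n}\les\|f\|_{n+2}+\|F\|_{L^2(I;X^n)} .
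\end{equation}

By Lemma \ref{lem-weight}, $\mathbf D$ is bounded from $\cZ^n$ to $\cY^n$, multiplication is bounded on $\cY^n\times\cY^n$, and polynomials in $y$ are bounded multipliers. The constants do not depend on $I$. Expand $(1+\omega)^{-1}$ and $\Lambda^{-1}$ in geometric series. It follows that $N$ is real analytic from a fixed ball of $\cZ^n$ into $\cY^n$, and that
\begin{equation}\label{Nlip}
\|N(\omega)-N(\tilde\omega)\|_{\cY^n}\les\big(\|\omega\|_{\cZ^n}+\|\tilde\omega\|_{\cZ^n}\big)\|\omega-\tilde\omega\|_{\cZ^n}.
\end{equation}
Choose $\delta_n$ so that $\omega\mapsto\mathcal K(f,N(\omega))$ has Lipschitz constant at most $\frac12$ on the ball of radius $2\delta_n$. The contraction principle gives (i) and \eqref{lip}. Then \eqref{quad} follows from \eqref{maxreg}, \eqref{Nlip} and \eqref{lip} with $\tilde\omega=0$. The equation gives $\sup_I\|\pl_t\omega\|_{n-2}\les\|\omega\|_{\cZ^n}$. Since $X^{n+2}\subset C^5$ and $X^{n-2}\subset C^1$ by \eqref{emb}, the bound \eqref{close} follows from \eqref{ansatz} and \eqref{chain}.

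\subsection{The higher order regularity}
We prove part (iii) of Proposition \ref{prop-ans}. We may take $t_1=0$.

{\em Step 1. Time and angular derivatives.} Fix $0<t_3<t_2$. For $\lambda$ near $1$ and a small skew-symmetric matrix $Q$, put $\omega^{\lambda,Q}(t,y)=\omega(\lambda t,e^{tQ}y)$ on $[0,t_3]$. Since $\mathcal F$ commutes with rotations, this function is a fixed point of
\[
f\mapsto\mathcal K\big(\omega(0),\ \lambda N(f)+(1-\lambda)\cA f+Qy\cdot\pl f\big)
\]
in the ball of radius $2\delta_n$ of $\cZ^n([0,t_3])$. This map is analytic in $(f,\lambda,Q)$. For $(\lambda,Q)$ near $(1,0)$, its Lipschitz constant in $f$ is at most $\frac34$. By uniqueness of the fixed point and the analytic implicit function theorem, $(\lambda,Q)\mapsto\omega^{\lambda,Q}\in C([0,t_3];C^5(\overline\B))$ is analytic.

Write $y=r\vartheta$ with $|\vartheta|=1$. For $t>0$, the map $Q\mapsto e^{tQ}\vartheta$ is an analytic submersion into the sphere near $Q=0$. So $\omega$ is an analytic function of $(t,\vartheta)\in(0,t_2)\times\pl\B$ with values in $C^5$ of the variable $r\in[0,1]$. Taking $r=1$ gives the analyticity claimed in (iii).

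{\em Step 2. A gain for normal components.} Let $\sC^k$ be the class of $C^\infty$ functions of $(t,\vartheta)$ with values in $C^k$ of the variable $r\in[\frac12,1]$. It is closed under products, composition with smooth functions, $\pl_t$ and $\bar\pl$. We claim that, for $k\ge2$,
\begin{equation}\label{flux}
\dv_y(\sigma^2\hat W)\in\sigma\sC^k+\sigma^2\sC^{k-1}\quad\text{and}\quad\hat W\in\sC^{k-1}\qquad\Longrightarrow\qquad y\cdot\hat W\in\sC^k .
\end{equation}
Use $s=\sigma$ as the radial variable and move the angular part of the divergence to the right side. Then $\pl_s(s^2r^{d-2}y\cdot\hat W)=sF_1+s^2F_0$ with $F_1\in\sC^k$ and $F_0\in\sC^{k-1}$. Hence
\[
r^{d-2}y\cdot\hat W=\int_0^1\lambda F_1(\lambda s)\,d\lambda+s^{-2}\int_0^s\lambda^2F_0(\lambda)\,d\lambda .
\]
The first term is in $\sC^k$. The $s$-derivative of the second is $F_0-2\int_0^1\lambda^2F_0(\lambda s)d\lambda\in\sC^{k-1}$. This proves \eqref{flux}.

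Let $J=\det\pl\eta=(1+\omega)^{d-1}\Lambda$. For a vector field $W(t,x)$ put $\hat W=(1+\omega)^4J(\pl\eta)^{-1}W\circ\eta$. The Piola identity gives
\[
\dv_y(\sigma^2\hat W)=J\,\big(\dv(q^2W)\big)\circ\eta,\qquad y\cdot\hat W=(1+\omega)^4\,\nu\cdot W\circ\eta,
\]
where $\nu=-J\nabla_\eta\sigma$. By \eqref{chain},
\[
\nu_i=(1+\omega)^{d-2}\Big((1+\omega)y_i+\sum_jy_j\bar\pl_{ij}\omega\Big),
\]
which contains no radial derivative of $\omega$.

{\em Step 3. Normal derivatives.} Put $P=(\Delta q^2)\circ\eta$ and $p=(\nabla q)\circ\eta$. By Step 1, the statement
\begin{equation}\label{ind}
\omega\in\sC^{k+1},\qquad P\in\sC^k
\end{equation}
holds for $k=2$. Assume it for some $k\ge2$. Then $\nu\in\sC^{k+1}$.

First take $W=V[q]$. Here $W\circ\eta=\nabla_\eta P-\kappa\eta\in\sC^{k-1}$ and $\dv(q^2W)=-2q\pl_tq$. By \eqref{chain}, $(\pl_tq)\circ\eta\in\sC^k$. So \eqref{flux} gives $\nu\cdot\nabla_\eta P\in\sC^k$. The operator $\nu\cdot\nabla_\eta$ has coefficients in $\sC^k$, and its coefficient of $\pl_r$ is $|\nu|^2/(Jr)>0$. Therefore $P\in\sC^{k+1}$.

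Next take $W=2\pl_{x_i}q\,\nabla q-|\nabla q|^2e_i$. Here $W\circ\eta\in\sC^k$ and $\dv(q^2W)=q\,\pl_{x_i}q\,\Delta q^2$. Moreover,
\[
Jp=-(1+\omega)^2\nu+\sigma J\nabla_\eta(1+\omega)^2\in\sC^{k+1}+\sigma\sC^k .
\]
So \eqref{flux}, with $k+1$ in place of $k$, shows that $2(\nu\cdot p)p-|p|^2\nu\in\sC^{k+1}$. The derivative of this expression in $p$ at $(\nu,p)=(y,-y)$ is $-2|y|^2\mathrm{Id}$, and $(\nu,p)$ is close to $(y,-y)$. By the implicit function theorem, $p\in\sC^{k+1}$. Now \eqref{ansatz} and \eqref{chain} give
\[
y\cdot(p+\eta)=(1+\omega)-(1+\omega)^2/\Lambda .
\]
Hence $\Lambda\in\sC^{k+1}$, which means $\omega\in\sC^{k+2}$. Thus \eqref{ind} holds for all $k$, and $\omega$ is smooth for $\frac12\le|y|\le1$.

In $\{q>0\}$, the function $q^2$ is a positive classical solution of the locally uniformly parabolic equation \eqref{conf}. It is smooth by the interior Schauder estimates. By \eqref{inverse}, $\omega$ is smooth in $\B$ as well. This finishes the proof of Proposition \ref{prop-ans}. \hfill$\Box$

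\section{Entropy and support estimates}
We now turn to the weak solution. Let $\mathfrak r(t)$ be the least number $\mathfrak r\ge1$ with $\supp u(t)\subset\overline{B_{\mathfrak r}}$, and put $\iota=2/(3d+12)$.

\begin{prop}\label{prop-weak}
{\rm(a)} The function $\sH_0(t)=\sH(u(t)|\sigma)$ is finite and nonincreasing, and
\begin{align}
&\sH_0(t)\les e^{-2\kappa t}&&\text{for }t\ge1,\label{decay}\\
&\mathfrak r(t')\le\max\{1,\mathfrak r(t)-(t'-t)\}+C\min\{1,\sH_0(t)\}^{\iota}&&\text{for }0\le t\le t'\le t+1.\label{radius}
\end{align}

{\rm(b)} Let $\omega$ be a small solution on $I=[t_1,t_2]$ and let $q=q[\omega]$. Assume that $\mathfrak r\le2$ on $I$, and put $E=\sH(u(t_1)|q(t_1))$. Then
\begin{equation}\label{stab}
\sup_I\sH(u|q)+\int_I\sI(u|q)\,dt\les E .
\end{equation}
If moreover $q(t_1)\ge-b_0$ on $\supp u(t_1)$ for some $b_0>0$, then
\begin{equation}\label{sweep}
q(t)\ge-CE^\iota\quad\text{on }\supp u(t),\qquad t_1+b_0\le t\le t_2 .
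\end{equation}
\end{prop}

The proof rests on Lemmas \ref{lem-ent}, \ref{lem-supp} and \ref{lem-rel}, and is completed at the end of the section.

\subsection{The entropy identity}
\begin{lem}\label{lem-ent}
We have $u\in L^\infty_{\rm loc}([0,\infty);L^{3/2})$ and $\sD(u)\in L^1_{\rm loc}([0,\infty))$. Let $\zeta,\pl_t\zeta,\nabla\zeta,\nabla^2\zeta$ be continuous on $[t_1,t_2]\times\R^d$, where $t_1\ge0$, and let $\zeta$ be constant outside a compact set. Then $\int\zeta u^{3/2}$ is absolutely continuous on $[t_1,t_2]$ and
\begin{equation}\label{ent}
\frac23\frac d{dt}\int\zeta u^{3/2}=\frac23\int\Big(\pl_t\zeta-\kappa x\cdot\nabla\zeta+\frac{\kappa d}2\zeta\Big)u^{3/2}-\int S:\nabla^2(\zeta w).
\end{equation}
\end{lem}

\begin{proof}
In this proof we use the original variables and a bounded time interval. By \eqref{rescale} and \eqref{stress}, it suffices to prove the two bounds for $h$, together with
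\begin{equation}\label{renorm}
\Big[\int\zeta G(h)\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\Big(G(h)\pl_t\zeta-\Delta h\,\dv\big(h\nabla(\zeta G'(h))\big)\Big)
\end{equation}
for $G(s)=\frac23s^{3/2}$.

{\em Step 1. A commutator estimate} (cf.\ \cite{DL}). Let $G(0)=G'(0)=0$ and $G''=a(s)/s$, where $a\ge0$ is smooth on $(0,\infty)$ and $a+s|a'|\le C\min\{1,\sqrt s\}$. Assume that either $\zeta\equiv1$ or $G'$ is bounded. In this step the constants may depend on $a$ and $\zeta$. With $\varphi=\zeta G'(h_\epsilon)$ and $\epsilon\le1$, the mollified equation gives
\[
\frac d{dt}\int\zeta G(h_\epsilon)=\int G(h_\epsilon)\pl_t\zeta-\int\Delta h_\epsilon\,\dv(h_\epsilon\nabla\varphi)-\int\mathcal C_\epsilon ,
\]
where
\[
\mathcal C_\epsilon=\big((h\Delta h)_\epsilon-h_\epsilon\Delta h_\epsilon\big)\Delta\varphi+\big((\Delta h\nabla h)_\epsilon-\Delta h_\epsilon\nabla h_\epsilon\big)\cdot\nabla\varphi .
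\]
The assumptions on $a$ and \eqref{harnack} imply
\begin{equation}\label{phib}
\epsilon|\nabla\varphi|+\epsilon^2|\Delta\varphi|\le C,\qquad h_\epsilon|\Delta\varphi|+|\nabla h_\epsilon||\nabla\varphi|\le C|\mathbf j(h_\epsilon)| .
\end{equation}

Put $\operatorname{Var}f=(|f|^2)_\epsilon-|f_\epsilon|^2$. The kernel $\rho$ is comparable to a product of two-sided exponential densities, so it satisfies the Poincar\'e inequality. This means $\operatorname{Var}f\le C\epsilon^2(|\nabla f|^2)_\epsilon$. With $\Theta^2=(|\nabla^2h|^2)_\epsilon$ we obtain, using \eqref{harnack} again,
\[
\operatorname{Var}\nabla h\le C\epsilon^2\Theta^2,\qquad\operatorname{Var}h\le C\epsilon^2\big(|\nabla h_\epsilon|^2+\operatorname{Var}\nabla h\big)\le C(h_\epsilon^2+\epsilon^4\Theta^2).
\]
The two differences in $\mathcal C_\epsilon$ are covariances. The Cauchy inequality and \eqref{phib} therefore give
\[
|\mathcal C_\epsilon|\le C\big(|\mathbf j(h_\epsilon)|+\Theta\big)(\operatorname{Var}\Delta h)^{1/2}.
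\]
The first factor is bounded in $L^2_{t,x}$ by Lemma \ref{lem-jet}, and $\iint\operatorname{Var}\Delta h=\iint(|\Delta h|^2-|\Delta h_\epsilon|^2)\to0$. Hence $\mathcal C_\epsilon\to0$ in $L^1_{t,x}$.

{\em Step 2. Integrability.} Let $f=h_\epsilon$. Integrating $\dv(a'(f)|\nabla f|^2\nabla f)$ and $\dv\big(a(f)(\Delta f\nabla f-\nabla^2f\nabla f)\big)$ gives the identity of \cite{DGG}:
\[
\int\Delta f\,\dv(a(f)\nabla f)=\int\Big(\tfrac23a(f)|\nabla^2f|^2+\tfrac13a(f)(\Delta f)^2-\tfrac13a''(f)|\nabla f|^4\Big).
\]
We use it with $\zeta\equiv1$ and the concave function $a(s)=\frac12\sqrt s/(1+\sqrt s/L)$, where $L>0$. All three terms on the right are then nonnegative, and $\int G(h_\epsilon(0))\le\frac23\int h_0^{3/2}$. Apply Step 1 and Fatou's lemma, first as $\epsilon\to0$ and then as $L\to\infty$. For every $t\ge0$ we get
\[
\int h^{3/2}(t)+c\int_0^t\sD(h)\le\int h_0^{3/2}.
\]
By \eqref{GN3}, $h^{5/2}$ is integrable in space and time.

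{\em Step 3. The identity.} Take $a(s)=\frac12\sqrt s\,(1-\chi(s/L))$, so that $G'$ is bounded. By \eqref{phib}, $\dv(h_\epsilon\nabla\varphi)$ is bounded in $L^2_{t,x}$, and along a subsequence it converges a.e.\ on $\{h>0\}$. Also $\Delta h_\epsilon\to\Delta h$ in $L^2_{t,x}$, and $\Delta h=0$ a.e.\ on $\{h=0\}$. So Step 1 yields \eqref{renorm} for this $G$. Uniformly in $L$, the last integrand in \eqref{renorm} is bounded by
\[
C|\Delta h|\big(h^{3/2}+h^{1/2}|\nabla^2h|+h^{-1/2}|\nabla h|^2\big),
\]
which is integrable by Step 2. Let $L\to\infty$.
\end{proof}

\subsection{The motion of the support}
\begin{lem}\label{lem-supp}
Let $I=[t_1,t_2]$ have length at most one. Let $\psi$ be continuous on $I\times\R^d$ and tend to $+\infty$ as $|x|\to\infty$, uniformly in $t$. On $\{\psi>0\}$, assume that $\pl_t\psi,\nabla\psi,\nabla^2\psi$ are continuous and that
\[
\pl_t\psi-\kappa x\cdot\nabla\psi\le0,\qquad\text{and}\qquad|\nabla\psi|^2+\psi|\nabla^2\psi|\les1\ \text{ where }u>0 .
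\]
Suppose that $u(t_1)=0$ on $\{\psi(t_1)>0\}$, and put $m=\sup_{t\in I}\int_{\{\psi(t)>0\}}u(t)$. Then $\psi(t)\le Cm^{1/(d+4)}$ on $\supp u(t)$ for all $t\in I$.
\end{lem}

\begin{proof}
We may assume $m>0$. For $s\ge0$ put $Y(s)=\iint_{\{\psi>s\}}u^{5/2}$. This is finite by Lemma \ref{lem-ent} and \eqref{GN3}. For $\ell>0$ let $\zeta=\chi((\psi-s)/\ell)$. On its support $\psi\ge\ell/2$, so $|\nabla\zeta|^2+|\nabla^2\zeta|\les\ell^{-2}$ where $u>0$. Moreover $\pl_t\zeta-\kappa x\cdot\nabla\zeta\le0$. Use \eqref{ent} with $\zeta^4$, together with \eqref{coer} and the Gronwall inequality. This gives
\begin{equation}\label{cacc}
\sup_I\int\zeta^4u^{3/2}+\iint|\nabla(\zeta u^{5/8})|^4\les\ell^{-4}Y(s).
\end{equation}

By \eqref{GN1} and \eqref{cacc}, $Y(s+\ell)\les(\ell^{-4}Y(s))^{a_1}m^{\frac52(1-a_1)}$. Since $4a_1/(1-a_1)=3d/2$, Young's inequality gives
\[
Y(\ell)\le2^{-1-3d/2}\,Y(\ell/2)+C\ell^{-3d/2}m^{5/2}.
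\]
We iterate this and use $Y(0)<\infty$ to get $Y(\ell)\les\ell^{-3d/2}m^{5/2}$. In particular,
\[
Y(s_0)\les s_0^{d+10}\qquad\text{for }s_0=m^{1/(d+4)} .
\]

Next apply \eqref{GN2} to $\chi((\psi-s-\ell)/\ell)u^{5/8}$, and bound both factors by \eqref{cacc}. We obtain
\[
Y(s+2\ell)\les\big(\ell^{-4}Y(s)\big)^{\frac{d+10}{d+6}}\qquad\text{for all }s\ge0,\ \ell>0 .
\]
Stampacchia's lemma \cite[Chapter II, Appendix B]{KS} says that if a nonnegative nonincreasing function satisfies $Y(s+\ell)\les\ell^{-\alpha}Y(s)^\beta$ with $\alpha>0$ and $\beta>1$, then it vanishes for $s\ge s_0+CY(s_0)^{(\beta-1)/\alpha}$. Here $(\beta-1)/\alpha=1/(d+10)$, so $Y(Cs_0)=0$. The conclusion holds at every time because $u\in C(I;L^1)$.
\end{proof}

Apply the lemma on $[t,t']$, where $t'\le t+1$, with $\psi=|x|-b$. Here $b$ is the affine function of time equal to $\mathfrak r(t)$ at $t$ and to $\max\{1,\mathfrak r(t)-(t'-t)\}$ at $t'$. On $\{\psi>0\}$ we have $\pl_t\psi-\kappa x\cdot\nabla\psi\le1-\kappa<0$. Therefore
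\begin{equation}\label{radius0}
\mathfrak r(t')\le\max\{1,\mathfrak r(t)-(t'-t)\}+C\Big(\sup_{[t,t']}\int_{|x|>1}u\Big)^{\frac1{d+4}} .
\end{equation}
Since $\mathfrak r(0)=1$ and the mass is $M_d$, it follows that
\begin{equation}\label{rough}
\mathfrak r(t)\les1+t .
\end{equation}
In particular, test functions need not have compact support in $x$. Testing \eqref{weak} with $x_i$ and using $\int\Delta h\,\nabla h=0$, we see that the center of mass stays at the origin.

\subsection{The relative entropy identity}
\begin{lem}\label{lem-rel}
Let $\omega$ be a small solution, and put $q=q[\omega]$, $V=V[q]$ and $\mathfrak e=\pl_tq-\mathcal R[q]$. Then $\sH(u|q)$ is absolutely continuous in time, and
\begin{equation}\label{relid}
\begin{split}
\frac d{dt}\sH(u|q)={}&-\int w^3\big(\tfrac23(\Delta g)^2+\tfrac43|\nabla^2g|^2\big)+\int u\big(2\Delta q\,|\nabla g|^2+4\nabla g\cdot\nabla^2q\,\nabla g\big)\\
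&+2\int ug\,\nabla\Delta q\cdot\nabla g-\frac12\int\mathfrak h\dv V-\int\mathfrak e\,u .
\end{split}
\end{equation}
\end{lem}

\begin{proof}
Use \eqref{ent} with $\zeta=1$, noting that $\frac{\kappa d}3\int u^{3/2}=-\kappa\int u\,x\cdot\nabla w$. Subtract the weak form of \eqref{conf} tested with $q$, and use \eqref{stress}. We obtain
\begin{equation}\label{rel1}
\frac d{dt}\sH=-\int S:\nabla^2g-\kappa\int u\,x\cdot\nabla g-\int(u-q_+^2)\pl_tq .
\end{equation}
Split $S=S_g+S_q$, where $S_f=w^3(\frac23\Delta f\,\mathrm{Id}+\frac43\nabla^2f)$. The part $S_g$ gives the first term of \eqref{relid}. For a.e.\ $t$, the field $w^3\nabla g=\frac14\nabla u^2-u^{3/2}\nabla q$ belongs to $W^{1,1}$. So we may integrate by parts in the other part:
\begin{align*}
-\int S_q:\nabla^2g&=\int u\big(2w\nabla\Delta q+2\Delta q\nabla w+4\nabla^2q\,\nabla w\big)\cdot\nabla g\\
&=\int u\big(V+\kappa x+2g\nabla\Delta q+2\Delta q\nabla g+4\nabla^2q\,\nabla g\big)\cdot\nabla g .
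\end{align*}
The second line uses $w=q+g$ and \eqref{VR}. The terms of \eqref{rel1} not yet accounted for are
\[
\int uV\cdot\nabla g-\int(u-q_+^2)\pl_tq=-\frac13\int u^{3/2}\dv V-\int u(\pl_tq+V\cdot\nabla q)+\int q_+^2\pl_tq .
\]
Now $\pl_tq+V\cdot\nabla q=\mathfrak e-\frac12q\dv V$ and $\mathfrak e\,q_+=0$. In particular, $\int q_+^2\pl_tq=-\frac16\int q_+^3\dv V$. By \eqref{density}, these terms add up to $-\frac12\int\mathfrak h\dv V-\int\mathfrak e\,u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-weak}]
(a) For $q=\sigma$, identity \eqref{relid} gives $\sH_0'\le-\kappa\sI(u|\sigma)$. We use the entropy inequality for the porous medium equation with exponent $3/2$ \cite{Otto,DD}: every compactly supported $0\le u\in H^1(\R^d)$ with $\int u=M_d$ satisfies
\[
\sH(u|\sigma)\le\tfrac12\sI(u|\sigma).
\]
Thus $\sH_0'\le-2\kappa\sH_0$.

To bound $\sH_0(1)$, put $F(t)=\int u^{3/2}$. H\"older's inequality and \eqref{GN3} give $F\les\sD(u)^{a_1/3}$. So \eqref{ent} and \eqref{coer} with $\zeta=1$ give $F'\le CF-cF^{3/a_1}$. Since $3/a_1>1$, we have $F(1)\le C$ whatever the value of $F(0)$. Together with \eqref{rough}, this gives $\sH_0(1)\le C$ and proves \eqref{decay}.

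By \eqref{density}, $\int_{1<|x|<2}u\les\sH_0^{2/3}$ and $\int_{|x|\ge2}u\les\sH_0$. Hence \eqref{radius} follows from \eqref{radius0}.

(b) The residual $\mathfrak e$ vanishes on $\{q\ge0\}$, and $\|\mathfrak e\|_{C^1}\les\delta_n$ by \eqref{close}. So on $\overline{B_2}$ we have
\[
|\mathfrak e|\les\delta_nq_-,\qquad|\dv V|+|\nabla^3q|+|\nabla^2q+\mathrm{Id}|\les\delta_n .
\]
Also $|wg|\le|U|+wq_-$, so Lemma \ref{lem-nh} gives $\int ug^2\les\sH+\sI$. Therefore \eqref{relid} implies
\[
\frac d{dt}\sH+\kappa\sI\le C\delta_n(\sH+\sI).
\]
For small $\delta_n$, the Gronwall inequality gives \eqref{stab}.

Let $t\ge t_1+b_0$. Apply Lemma \ref{lem-supp} on $[t_1,t]$ with $\psi=-q-b$, where $b$ is affine in time, $b(t_1)=b_0$ and $b(t)=0$. On $\{\psi>0\}\subset\{q<0\}$ we have $|x|\ge1-C\delta_n$. Hence
\[
\pl_t\psi-\kappa x\cdot\nabla\psi\le1+C\delta_n-\kappa|x|^2<0 .
\]
The bounds on the derivatives of $\psi$ hold on $\overline{B_2}$. Finally, $\int_{\{q<0\}}u\les\sH^{2/3}\les E^{2/3}$. This proves \eqref{sweep}.
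\end{proof}

\section{Correction of the ansatz}
The following proposition is the step in which the relative entropy improves. It is a statement at a fixed time. Fix an even $n\ge d+12$ and put $K_0=(d+3)(n+3)$.

\begin{prop}\label{prop-corr}
There is $\ell_*=\ell_*(d,n)>0$ with the following property. Let $0<\ell\le\ell_*$ and $0<\varepsilon\le\ell^{K_0}$. Let $\|\omega\|_{n+2}\le\delta_n$ and $q=q[\omega]$. Suppose that $0\le u\in H^1(\R^d)$ satisfies
\[
q\ge-\ell\ \text{ on }\supp u,\qquad\sH(u|q)+\sI(u|q)\le\varepsilon^2 .
\]
Then there is $\xi\in C_c^\infty(\B)$ with $\|\xi\|_{n+2}\le\ell$ such that $q'=q[\omega+\xi]$ satisfies
\begin{equation}\label{gain}
q'\ge-C\ell\ \text{ on }\supp u,\qquad\sH(u|q')\le C\ell\varepsilon^2 .
\end{equation}
\end{prop}

\begin{proof}
{\em Step 1. The nonlinear terms.} Lemma \ref{lem-nh} gives $\|z\|_{L^2}+\|U\|_{H^1}\les\varepsilon$. Since $z^2\le|U|$, the Sobolev inequality gives $\int|z|^{4+4/d}\les\varepsilon^{2+2/d}$. Interpolating with the $L^2$ bound, we find $\int z^4\les\varepsilon^{2+2/(d+2)}$. Since $K_0\ge2(d+2)$, it follows that
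\begin{equation}\label{cubic}
\|z^2\|_{L^2}\les\ell^2\varepsilon,\qquad\int|z|^3\les\ell^2\varepsilon^2 .
\end{equation}

{\em Step 2. The correction in the variable $x$.} Let $U_{\ell^2}$ be the mollification of $U$ at scale $\ell^2$, and put
\[
\chi_\ell=\chi(q/\ell),\qquad\phi=\frac{\chi_\ell\,U_{\ell^2}}{2q}.
\]
We have $\|U_{\ell^2}\|_{C^1}\les\ell^{-d}\varepsilon$ and $\|U-U_{\ell^2}\|_{L^2}\les\ell^2\varepsilon$. Also $q\ge\ell/2$ on the support of $\chi_\ell$. Hence
\begin{equation}\label{phiC1}
\|\phi\|_{C^1}\les\ell^{-d-2}\varepsilon .
\end{equation}
On $\{q>0\}$ we have $U=2qz+z^2$. Therefore \eqref{cubic} gives
\begin{equation}\label{phiz}
\|\chi_\ell z-\phi\|_{L^2}=\Big\|\chi_\ell\,\frac{U-U_{\ell^2}-z^2}{2q}\Big\|_{L^2}\les\ell\varepsilon .
\end{equation}

{\em Step 3. The correction on the fixed ball.} Define
\[
\mathfrak b=2(1+\omega)\sigma-y\cdot(\nabla q)\circ\eta,\qquad\xi_0=(\phi\circ\eta)/\mathfrak b .
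\]
Since $2\sigma+|y|^2=1$, we have $\|\mathfrak b-1\|_{C^1(\overline\B)}\les\delta_n$. So $\xi_0$ obeys the bound \eqref{phiC1}, and it is supported in $\{\sigma\ge\ell/4\}$. Let $\xi$ be the mollification of $\xi_0$ at scale $\ell^{d+3}$ by a compactly supported kernel. Then $\xi\in C_c^\infty(\B)$ and
\[
\|\xi-\xi_0\|_{L^\infty}\les\ell\varepsilon,\qquad\|\xi\|_{n+2}\les\ell^{-(d+3)(n+2)}\varepsilon\le\ell^{d+3}.
\]
In particular, $\|\xi\|_{n+2}\le\ell$ if $\ell_*$ is small.

The maps $\eta$ and $\eta'=\eta+\xi y$ agree on $\pl\B$, so $\{q'>0\}=\{q>0\}$. Both $q_-$ and $q_-'$ are comparable to the distance from this set. This proves the first claim in \eqref{gain}.

At $x=\eta'(y)$ with $y\in\B$, formula \eqref{ansatz} and Taylor's theorem give
\[
q'(x)-q(x)=(1+\omega+\xi)^2\sigma-q(\eta+\xi y)=\mathfrak b\xi+O(\xi^2),\qquad\phi(x)=\mathfrak b\xi_0+O(\|\phi\|_{C^1}|\xi|).
\]
Consequently,
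\begin{equation}\label{qphi}
\|q'_+-q_+-\phi\|_{L^\infty}\les\ell\varepsilon+\ell^{-2d-4}\varepsilon^2\les\ell\varepsilon .
\end{equation}

{\em Step 4. The new relative entropy.} Put $z'=w-q_+'$. By \eqref{density},
\[
\sH(u|q')\le\int q'_-u+\int q'_+(z')^2+\int|z'|^3 .
\]
The first integral is at most $C\ell\int_{\{q\le0\}}z^2\les\ell\varepsilon^2$. By \eqref{phiz} and \eqref{qphi},
\[
\|z'-(1-\chi_\ell)z\|_{L^2}\les\ell\varepsilon .
\]
Moreover $q'_+\les\ell$ on the support of $1-\chi_\ell$. So the second integral is at most $C\ell\varepsilon^2$. By \eqref{cubic}, \eqref{phiC1} and \eqref{qphi}, the third is at most $C\ell^2\varepsilon^2+C\ell^{-3d-6}\varepsilon^3\les\ell\varepsilon^2$.
\end{proof}

\section{Proof of Theorems \ref{crit} and \ref{main}}
\begin{proof}[Proof of Theorem \ref{crit}]
We may assume $\delta\le\delta_n/C_n$. Put
\[
K=K_0+1,\qquad\ell_{k+1}=\ell_k^{1+\frac1{4K}},\qquad\epsilon_0=\ell_0^{2K}.
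\]
The number $\ell_0\le\ell_*$ is chosen small in terms of $d,n,\delta$. In particular, we require
\begin{equation}\label{sums}
2\sum_{k\ge0}\ell_k^{1/4}\le\frac12,\qquad C_n\sum_{k\ge0}\ell_k\le\delta .
\end{equation}
By \eqref{radius}, $\mathfrak r\le2$ on $[t_0,t_0+1]$.

We construct increasing times $t_k\le t_0+2\sum_{j<k}\ell_j^{1/4}$ and small solutions $\omega_k$ on $I_k=[t_k,t_0+1]$ such that $q_k=q[\omega_k]$ satisfies
\begin{subequations}\label{hyp}\begin{align}
&\sH(u(t_k)|q_k(t_k))\le\ell_k^{2K},\label{hyp1}\\
&q_k(t_k)\ge-\ell_k^{1/4}\ \text{ on }\supp u(t_k),\label{hyp2}\\
&\|\omega_k\|_{\cZ^n(I_k)}\le C_n\sum_{j<k}\ell_j .\label{hyp3}
\end{align}\end{subequations}
For $k=0$ take $\omega_0=0$.

Assume \eqref{hyp} for some $k$. By \eqref{stab},
\begin{equation}\label{stabk}
\sup_{I_k}\sH(u|q_k)+\int_{I_k}\sI(u|q_k)\,dt\le C\ell_k^{2K}.
\end{equation}
Here and below the constants do not depend on $k$. Since $2K\iota\ge2$, estimate \eqref{sweep} gives
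\[
q_k(t)\ge-C\ell_k^2\ge-\ell_k\quad\text{on }\supp u(t),\qquad t_k+\ell_k^{1/4}\le t\le t_0+1 .
\]
By \eqref{stabk}, we can choose $t_{k+1}\in[t_k+\ell_k^{1/4},t_k+2\ell_k^{1/4}]$ at which $u\in H^1$ and
\[
\sH(u|q_k)+\sI(u|q_k)\le\varepsilon^2:=C\ell_k^{2K-1/4}\le\ell_k^{2K_0}.
\]
Proposition \ref{prop-corr}, applied at this time with $\ell=\ell_k$, provides a correction $\xi_k$. By \eqref{hyp3} and \eqref{sums}, the datum $\omega_k(t_{k+1})+\xi_k$ has norm at most $\delta$ in $X^{n+2}$. Let $\omega_{k+1}$ be the small solution on $I_{k+1}$ with this datum. By \eqref{lip},
\begin{equation}\label{cauchy}
\|\omega_{k+1}-\omega_k\|_{\cZ^n(I_{k+1})}\le C_n\ell_k ,
\end{equation}
which gives \eqref{hyp3} for $k+1$. By \eqref{gain}, at time $t_{k+1}$ we have
\[
\sH(u|q_{k+1})\le C\ell_k^{2K+3/4}\le\ell_k^{2K+1/2}=\ell_{k+1}^{2K},\qquad q_{k+1}\ge-C\ell_k\ge-\ell_{k+1}^{1/4}\ \text{ on }\supp u .
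\]
This completes the induction.

Every $I_k$ contains $I=[t_0+\frac12,t_0+1]$. By \eqref{cauchy} and \eqref{sums}, the sequence $\omega_k$ converges in $\cZ^n(I)$ to some $\omega$ of norm at most $\delta$. By \eqref{Nlip}, the limit solves \eqref{pert}. Since $q_k\to q[\omega]$ uniformly, \eqref{stabk} gives $\sH(u(t)|q[\omega](t))=0$ for every $t\in I$. Hence $u=q[\omega]_+^2$ on $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\em Step 1. Every solution eventually satisfies the criterion.} Let $0<\epsilon\le\frac12$. By \eqref{decay} and \eqref{radius}, there is $t_\epsilon=t_\epsilon(d)$ such that
\[
\sH_0(t)\le\epsilon,\qquad\mathfrak r(t+1)\le\max\{1+\epsilon,\mathfrak r(t)-\tfrac12\}\qquad\text{for }t\ge t_\epsilon .
\]
Together with \eqref{rough}, this shows that $\mathfrak r(t)\le1+\epsilon$ after a time that depends only on $d$ and $\epsilon$.

Now apply Theorem \ref{crit}. For each even $n\ge d+12$ and $0<\delta\le\delta_n$, there is a time $\tau(d,n,\delta)$ such that, for all $t\ge\tau(d,n,\delta)$,
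\begin{equation}\label{window}
u=q[\omega]_+^2\ \text{ on }[t,t+\tfrac12],\qquad\omega\text{ solves \eqref{pert}},\qquad\|\omega\|_{\cZ^n([t,t+\frac12])}\le\delta .
\end{equation}
By \eqref{inverse}, $u$ determines $\omega$. So $\omega$ does not depend on the interval, on $n$ or on $\delta$.

{\em Step 2. Regularity.} Take the least admissible $n$ and a small $\delta=\delta(d)$. By Proposition \ref{prop-ans}(iii), $\omega$ is smooth on $\overline\B$ and analytic on $\pl\B$, jointly with time, for $t\ge\tau_*:=\tau(d,n,\delta)+1$. By \eqref{close}, $\nabla^2q\le-\frac12\mathrm{Id}$, and on the free boundary we have
\[
\nabla q=-x+O(\delta),\qquad\nabla\Delta q^2=\kappa x+O(\delta),\qquad|x|=1+O(\delta).
\]
Return to the original variables by \eqref{rescale}. This proves (i), (ii) and the representation in (iii). Since $e^{\kappa(d+4)\tau}=1+(d+4)\kappa At/R^{d+4}$, the time $\tau_*$ corresponds to $T_*=C_*R^{d+4}/M$.

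{\em Step 3. The rate.} We use the rescaled time again. Given $k$, choose $n$ so that $X^{n+2}\subset C^k(\overline\B)$. Conservation of the mass and of the center of mass gives, for each affine function $\varphi$,
\[
0=\int\varphi\,(u-\sigma_+^2)\,dx=\int_\B\big((\varphi\circ\eta)(1+\omega)^4J-\varphi\big)\sigma^2dy=2\int_\B\varphi\,\omega\,\sigma\,dy+O(\|\omega\|_{C^1}^2).
\]
The last equality uses $J=1+\dv(\omega y)+O(\|\omega\|_{C^1}^2)$, an integration by parts, and $2\sigma+|y|^2=1$.

Put $a(t)=\|\omega(t)\|_{n+2}$. The projection of $\omega(t)$ onto the affine functions is thus $O(a(t)^2)$. By \eqref{window}, \eqref{quad} and \eqref{gap},
\[
a(t+\tfrac12)\le e^{-\mu/2}\big(1+Ca(t)\big)a(t),\qquad a(t)\le\delta,\qquad\text{for }t\ge\tau(d,n,\delta).
\]
For small $\delta=\delta(d,n)$, this first gives geometric decay of $a(t+j/2)$ in $j$. The product of the factors $1+Ca(t+j/2)$ is then bounded, and therefore $a(t)\les e^{-\mu t}$. Since $\mu=\kappa(d+4)\beta_d$, this is \eqref{rate} in the original time.
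\end{proof}

\end{document}
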